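\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\FL}{\mathcal FL}
\newcommand{\M}{\mathcal M}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Car}{\mathcal C}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[mKdV in Fourier--Lebesgue spaces]{Sharp global well-posedness for the modified KdV equation in Fourier--Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gr\"unrock and Vega proved that the modified KdV equation on the line is locally well-posed in $\wh{H^r_s}$ for $1<r\le2$ and $s\ge\frac12-\frac1{2r}$. They left the critical case $(s,r)=(0,1)$ open. For real data and both signs of the nonlinearity, we prove global well-posedness in their whole range, and also for $r=1$, $s>0$. For every other pair with $1\le r<2$, including the critical one, we prove norm inflation. The global result rests on an almost conservation law for each individual Fourier coefficient, whose error is controlled by the Carleson operator.
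\end{abstract}

\maketitle

\section{Introduction}

We consider real-valued solutions on $\R\times\R$ of
\begin{equation}\label{mkdv}
u_t+u_{xxx}=2\sigma(u^3)_x,\qquad u(0)=u_0,\qquad \sigma\in\{1,-1\}.
\end{equation}
For $\sigma=-1$, the function $\sqrt2u$ solves the equation in \cite{GV}. Put $\wh f(\xi)=\int e^{-ix\xi}f\,dx$ and $\jb\xi=(1+\xi^2)^{1/2}$. The spaces $\FL^{s,p}$ and $X^{s,b}_p$ have the norms
\[
\|f\|_{s,p}=\|\jb\xi^s\wh f\|_{L^p},\qquad
\|u\|_{X^{s,b}_p}=\|\jb\xi^s\jb{\tau-\xi^3}^b\mathcal F_{t,x}u\|_{L^p},
\]
and $X^{s,b}_p(I)$ is the space of restrictions to a time interval $I$. In the notation of \cite{GV}, $\FL^{s,p}=\wh{H^r_s}$ with $p=r'$, and $\frac12-\frac1{2r}=\frac1{2p}$. The space $\FL^{0,\infty}$ is invariant under the scaling of \eqref{mkdv}.

Schwartz data give unique solutions in $C^\infty(\R;\Sch)$, both for \eqref{mkdv} and for the cubic Schr\"odinger equation \cite{Ka,Ts}. We call these \emph{Schwartz solutions}.

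\subsection*{Known results}

\emph{Local theory.} Gr\"unrock and Vega \cite{GV}, extending \cite{KPV93,G04}, proved local well-posedness in $\FL^{s,p}$ for $2\le p<\infty$ and $s\ge\frac1{2p}$. Correia and C\^ote \cite{CC} proved it for $p=\infty$ and $s>0$. Chen, Guo and Huang \cite{CGH} proved it, by contraction, in the larger spaces $\M^{p,d}$ with norm
\[
\|f\|_{\M^{p,d}}=\big\|\jb k^{\frac1{2p}}\|\wh f\|_{L^p([k,k+1))}\big\|_{\ell^d(\mathbb Z)},
\qquad 2\le p<\infty,\quad p\le d\le\infty .
\]
Note that $\M^{p,p}=\FL^{1/(2p),p}$.

\emph{Global theory.} For $p=2$ and $s\ge\frac14$ the solutions are global \cite{CKSTT,Guo,Ki}. Harrop-Griffiths, Killip and Vi\c san \cite[Theorem 1.1]{HKV} proved that for every $\nu>-\frac12$ the Schwartz flow extends to a continuous map $\R\times H^\nu\to H^\nu$. Global well-posedness is also known in $L^2$-based modulation spaces \cite{OW2,HKVZ}, including $\M^{2,d}$ for $d<\infty$.

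These results continue the solutions of \cite{GV} in larger spaces, but they do not exclude blow-up of the $\FL^{s,p}$ norm when $p>2$. The lack of a global theory in Fourier--Lebesgue spaces is noted in the introductions of \cite{OW2,HKV}. Global well-posedness in $\M^{p,d}$ is posed as a question in \cite[Remark 1]{CGH}.

\emph{Negative results.} For $-\frac1p<s<\frac1{2p}$, the known obstructions are failure of uniform continuity or of smoothness of the flow \cite{KPV01,CCT,G04,CGH}. They do not exclude well-posedness, which does hold in this range when $p=2$, by \cite{HKV}. At critical scaling, the focusing problem is unstable under weak approximation of Dirac data \cite{BPS}. Well-posedness in $\FL^{0,\infty}$ was left open in \cite{GV}, even for small data, and is not settled in \cite{CC,CGH}.

\subsection*{New results}

\begin{theorem}[Global well-posedness]\label{T:gwp}
\textup{(a)} Let $2\le p<\infty$ and $s\ge\frac1{2p}$. There is $b>1-\frac1p$ such that for every real $u_0\in\FL^{s,p}$, equation \eqref{mkdv} has a unique solution $u\in C(\R;\FL^{s,p})$ which lies in $X^{s,b}_p([-T,T])$ for all $T$. The map $u_0\mapsto u\in X^{s,b}_p([-T,T])$ is Lipschitz on bounded sets.

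\textup{(b)} Let $s>0$ and let $u_0\in\FL^{s,\infty}$ be real. For large finite $P$, part \textup{(a)} applies in $\FL^{s-2/P,P}\supset\FL^{s,\infty}$, and the solution satisfies
\[
e^{t\partial_x^3}u(t)\in C(\R;\FL^{s,\infty}).
\]
For every $T$, the map $u_0\mapsto e^{t\partial_x^3}u\in C([-T,T];\FL^{s,\infty})$ is Lipschitz on bounded sets.
\end{theorem}

The Airy group appears in (b) because it is not strongly continuous on $\FL^{s,\infty}$. The main step in the proof is the following a priori bound.

\begin{theorem}\label{T:bound}
Let $2\le p<\infty$ and $p\le d\le\infty$. Every Schwartz solution of \eqref{mkdv} satisfies
\begin{equation}\label{bound}
\|u(t)\|_{\M^{p,d}}\le C_{p,d}\,(1+|t|)\,(1+\|u_0\|_{\M^{p,d}})^{6p+2}\,\|u_0\|_{\M^{p,d}},\qquad t\in\R .
\end{equation}
\end{theorem}

For $p>2$, the range of Theorem \ref{T:gwp} cannot be enlarged, even for small data and short times.

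\begin{theorem}[Norm inflation]\label{T:ill}
Suppose that $2<p\le\infty$ and $s<\frac1{2p}$, or that $(s,p)=(0,\infty)$. For every real $f\in\Sch$, every $t_0\ne0$ and every $\delta>0$, there is a Schwartz solution of \eqref{mkdv} with
\[
\|u(0)-f\|_{s,p}<\delta,\qquad \|u(t_0)\|_{s,p}>\delta^{-1}.
\]
If $(s,p)=(0,\infty)$, one can also require $\|u(0)-f\|_{L^2}<\delta$.
\end{theorem}

Thus, \emph{for $2<p\le\infty$, equation \eqref{mkdv} is well-posed in $\FL^{s,p}$ if and only if $s\ge\frac1{2p}$ and $(s,p)\neq(0,\infty)$, and it is then globally well-posed.} In particular, the open problem of \cite{GV} has a negative answer. Moreover, generic solutions leave the space at once.

\begin{corollary}\label{C:generic}
If $2<p<\infty$ and $-\frac1p<s<\frac1{2p}$, let $Y$ be the space of real elements of $\FL^{s,p}$. If $(s,p)=(0,\infty)$, let $Y$ be the Banach space of real $f$ with $\wh f\in L^2\cap C_0$. For all $u_0$ in a dense $G_\delta$ subset of $Y$, the solution given by \cite{HKV} satisfies $u(t)\notin\FL^{s,p}$ for every rational $t\ne0$.
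\end{corollary}

The method has two further consequences.

\begin{corollary}\label{C:more}
Let $2\le p<\infty$.

\textup{(a)} Equation \eqref{mkdv} is globally well-posed in $\M^{p,d}$ for $p\le d<\infty$. For data in $\M^{p,\infty}$, the solution given by \cite{HKV} stays in that space and obeys \eqref{bound}.

\textup{(b)} The cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\Psi_t+\Psi_{xx}=2\sigma|\Psi|^2\Psi
\end{equation}
is globally well-posed in $\FL^{0,p}(\R)$.
\end{corollary}

Gr\"unrock \cite{G05} proved (b) locally in time, and globally for $p<\frac52$.

\subsection*{Method}

We use the Lax pair of \cite{AKNS}. Conserved quantities at negative regularity come from \cite{KVZ,KT}, and Oh and Wang \cite{OW1} combined them with Galilean boosts. Those quantities control local $L^2$ averages of $\wh u$. Our new tool is a normalized squared eigenfunction whose integral tracks the single value $\wh u(t,\xi)$. The terms containing $u^2$ cancel from its time derivative, which can therefore be estimated in a negative Sobolev norm at each fixed time. A related change of unknown is used in \cite{HKV}. For the link between Jost solutions and the Carleson operator, see \cite{MTT}.

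Theorem \ref{T:ill} uses the small dispersion limit and the Schr\"odinger approximation of \eqref{mkdv}, as in \cite{CCT,CCT2}. We justify the approximation by an energy argument in the spirit of \cite{KSM}. The critical case uses two-phase geometric optics (compare \cite{CDS}): a small fast wave crosses one half of a truncated $1/x$ profile and rotates its phase. This destroys the cancellation that kept the Fourier transform small.

\section{An almost conservation law for one Fourier coefficient}

For $\alpha,\beta\in\R$, consider complex solutions $q\in C^\infty(\R;\Sch)$ of
\begin{equation}\label{hirota}
q_t=i\alpha(q_{xx}-2q^2r)-\beta(q_{xxx}-6qrq_x),\qquad r:=\sigma\bar q .
\end{equation}
Define the Carleson operator by
\[
\Car[f](\xi)=\sup_{y\in\R}\Big|\int_y^\infty e^{-ix\xi}f(x)\,dx\Big| .
\]
Fix $0<\gamma<\frac12$. In this section, constants depend only on $\gamma$, and
\[
\|q\|^2:=\|q\|_{H^{-\gamma}}^2=\frac1{2\pi}\int\jb\eta^{-2\gamma}|\wh q(\eta)|^2d\eta .
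\]

\begin{proposition}\label{P:key}
There is $\delta_1>0$ such that, if $m:=\|q(0)\|\le\delta_1$, then for all $t\in\R$,
\[
|\wh q(t,0)-\wh q(0,0)|\lesssim m^2\big(\Car[q(t)](0)+\Car[q(0)](0)\big)+\big(1+(|\alpha|+|\beta|)|t|\big)m^3 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: estimates at a fixed time.}
Let $K=(1+\partial_x)^{-1}$. It is convolution with the probability density $e^{-x}1_{x>0}$, and it is an isometry from $H^{-\gamma}$ to $H^{1-\gamma}$.

Since $1-\gamma>\frac12$, the space $H^{1-\gamma}$ is an algebra contained in $L^\infty$. By interpolation and duality, multiplication by an element of $H^{1-\gamma}$ or of $W^{1,\infty}$ is bounded on $H^{\pm\gamma}$. The transpose of $K$ maps $L^\infty$ to $W^{1,\infty}$, so duality also gives
\begin{equation}\label{L1}
\|K(fg)\|_{L^1}\lesssim\|f\|_{H^{-\gamma}}\|g\|_{H^\gamma}.
\end{equation}

Let $q\in\Sch$ with $\|q\|\le\delta_0$, where $\delta_0$ is small. By contraction, the Riccati equation
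\begin{equation}\label{riccati}
\phi=Kq-K(r\phi^2)
\end{equation}
has a solution with $\|\phi\|_{H^{1-\gamma}}\le2\|q\|$ and $\|\phi\|_{L^\infty}\le\frac12$. By \eqref{L1} and the product estimates,
\begin{equation}\label{phi}
\|\phi-Kq\|_{L^1}+\|\phi-Kq\|_{L^2}\lesssim\|q\|^3 .
\end{equation}
Define
\[
z=\frac{\phi}{1-\sigma|\phi|^2},\qquad n=\frac{1+\sigma|\phi|^2}{1-\sigma|\phi|^2},\qquad
\theta(x)=2\Im\int_{-\infty}^xr\phi ,
\]
\[
E(q)=\frac\sigma2\int(n-1)\,dx=\int\frac{|\phi|^2\,dx}{1-\sigma|\phi|^2},\qquad R(q)=\int e^{i\theta}z\,dx .
\]
The algebra property and \eqref{phi} give
\begin{equation}\label{zn}
\|z\|_{H^{1-\gamma}}\lesssim\|q\|,\qquad \|n-1\|_{H^{1-\gamma}}\lesssim\|q\|^2,\qquad
E(q)=\|Kq\|_{L^2}^2+O(\|q\|^4).
\end{equation}

Put $\vartheta=K\theta_x$ and $\Theta(x)=\int_{-\infty}^x\vartheta$. These functions are real, $\theta=\vartheta+\Theta$, and
$\|\vartheta\|_{H^{1-\gamma}}+\|\vartheta\|_{L^1}\lesssim\|q\|^2$. In particular $\|e^{i\Theta}\|_{W^{1,\infty}}\lesssim1$, so
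\begin{equation}\label{w}
\|e^{i\theta}z\|_{H^\gamma}\lesssim\|e^{i\vartheta}z\|_{H^{1-\gamma}}\lesssim\|q\| .
\end{equation}
Each of $(e^{i\vartheta}-1)z$, $z-\phi$ and $\phi-Kq$ is $O(\|q\|^3)$ in $L^1$. Hence $R(q)=\int e^{i\Theta}Kq+O(\|q\|^3)$. By Fubini's theorem,
\[
\int e^{i\Theta}Kq=\int q+i\int\vartheta(y)e^{i\Theta(y)}\Big(\int_y^\infty Kq\Big)dy .
\]
Since $Kq$ is an average of translates of $q$, the inner integral is bounded by $\Car[q](0)$. Therefore
\begin{equation}\label{R}
|R(q)-\wh q(0)|\lesssim\|q\|^2\,\Car[q](0)+\|q\|^3 .
\end{equation}

\emph{Step 2: the Jost solution.}
In Steps 2 and 3 we work on a time interval on which $\|q(t)\|\le\delta_0$. Consider the system
\begin{equation}\label{lax}
\psi_x=\begin{pmatrix}\frac12&r\\ q&-\frac12\end{pmatrix}\psi,\qquad
\psi_t=\mathsf V\psi,\qquad \mathsf V=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf C&-\mathsf A\end{pmatrix},
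\end{equation}
where
\begin{align*}
\mathsf A&=i\alpha(qr-\tfrac12)+\beta(qr_x-rq_x+qr-\tfrac12),\\
\mathsf B&=-i\alpha(r_x+r)-\beta(r_{xx}+r_x+r-2qr^2),\\
\mathsf C&=i\alpha(q_x-q)-\beta(q_{xx}-q_x+q-2q^2r).
\end{align*}
Its compatibility conditions are
\[
\mathsf A_x=r\mathsf C-q\mathsf B,\qquad q_t=\mathsf C_x+\mathsf C-2q\mathsf A,\qquad r_t=\mathsf B_x-\mathsf B+2r\mathsf A .
\]
The first is an identity. The other two are \eqref{hirota} and its conjugate.

The Volterra system
\[
\mu_1(x)=1+\int_{-\infty}^xr\mu_2,\qquad \mu_2=K(q\mu_1)
\]
has a unique bounded solution. Its iteration series can be differentiated termwise in $t$, and the equations then show that $\mu_2$ and $\partial_x\mu_1$ are smooth in $t$ with values in $\Sch$. By \eqref{riccati} and uniqueness,
\[
\mu_1=\exp\int_{-\infty}^xr\phi,\qquad \mu_2=\phi\mu_1 .
\]
Thus $\phi$ is also smooth in $t$ with values in $\Sch$. This justifies the differentiations and integrations by parts below.

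The function $\psi=e^{x/2-(i\alpha+\beta)t/2}\mu$ solves the first equation of \eqref{lax}. By compatibility, so does $\psi_t-\mathsf V\psi$. Moreover $e^{-x/2}(\psi_t-\mathsf V\psi)$ is bounded and tends to $0$ as $x\to-\infty$. It therefore solves the homogeneous Volterra system, and vanishes. So $\psi$ solves both equations of \eqref{lax}.

\emph{Step 3: the time derivatives of $E$ and $R$.}
Set
\[
W=\psi_1\psi_2,\qquad D=q\psi_1^2-r\psi_2^2,\qquad P_\pm=q_x\psi_1^2\pm r_x\psi_2^2,
\]
\[
\rho=|\psi_1|^2-\sigma|\psi_2|^2>0,\qquad S=|\psi_1|^2+\sigma|\psi_2|^2,\qquad Z=\bar\psi_1\psi_2 .
\]
The first equation of \eqref{lax} gives
\begin{gather*}
W_x=q\psi_1^2+r\psi_2^2,\qquad P_-=D_x-W_x,\qquad P_+=W_{xx}-D-4qrW,\\
q_{xx}\psi_1^2+r_{xx}\psi_2^2=\partial_xP_+-P_--2(qr)_xW,\\
\rho_x=S,\qquad S_x=\rho+4\Re(rZ),\qquad Z_x=qS .
\end{gather*}
The second gives
\[
W_t=\mathsf C\psi_1^2+\mathsf B\psi_2^2,\qquad
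\rho_t=2S\Re\mathsf A+2\Re\big((\mathsf B-\sigma\bar{\mathsf C})Z\big).
\]
Here $2\Re\mathsf A=\beta(2qr-1)$ and $\mathsf B-\sigma\bar{\mathsf C}=-2i\alpha r-2\beta r_x$. Substituting the identities above, we obtain
\begin{align}
W_t&=J_x,\qquad J=i\alpha(D-2W)+\beta(-W_{xx}+6qrW+3D-3W),\label{Wt}\\
\rho_t&=4\alpha\Im(rZ)+\beta(-S_{xx}+6qrS).\label{rhot}
\end{align}

We have $S/\rho=n$ and $Z/\rho=z$. Hence $n_t=\partial_x(\rho_t/\rho)$, and the first formula for $\rho_t$ shows that $\rho_t/\rho\to-\beta$ as $x\to\pm\infty$. It follows that
\begin{equation}\label{Et}
\frac d{dt}E(q)=0 .
\end{equation}

Now let $w=W/\rho=e^{-i\alpha t}e^{i\theta}z$. Write $\equiv$ for equality up to the $x$-derivative of a Schwartz function. Then $w_t\equiv\rho^{-2}(JS-W\rho_t)$. The terms with $6qr$ in \eqref{Wt} and \eqref{rhot} cancel, and we are left with
\[
w_t\equiv\alpha\Big[in\Big(\frac D\rho-2w\Big)-4w\Im(rz)\Big]
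+\beta\Big[\frac{(WS_x-W_xS)_x}{\rho^2}+3n\Big(\frac D\rho-w\Big)\Big].
\]
Since $D=W_x-2r\phi W$ and $\rho_x=n\rho$, we have
\[
\frac D\rho=w_x+nw-2r\phi w,\qquad
\frac{(WS_x-W_xS)_x}{\rho^2}\equiv2n(wn_x-nw_x)\equiv6nn_xw .
\]
Therefore $w_t\equiv(-i\alpha+\alpha G_1+\beta G_2)w$, where
\begin{align*}
G_1&=i(n-1)^2-in_x-2inr\phi-4\Im(rz),\\
G_2&=(6n-3)n_x+3n(n-1)-6nr\phi .
\end{align*}
By \eqref{zn} and the product estimates, $\|G_j\|_{H^{-\gamma}}\lesssim\|q\|^2$. With \eqref{w}, this gives
\begin{equation}\label{Rt}
\Big|\frac d{dt}R(q)\Big|=\Big|\int e^{i\theta}z\,(\alpha G_1+\beta G_2)\,dx\Big|\lesssim(|\alpha|+|\beta|)\|q\|^3 .
\end{equation}

\emph{Step 4: smallness persists.}
We argue as in \cite{KVZ,KT}. For $\lambda\ge1$, the function $q^\lambda(t,x)=\lambda^{-1}q(t,x/\lambda)$ solves \eqref{hirota} with parameters $(\lambda^2\alpha,\lambda^3\beta)$, and
\[
\|q^\lambda\|^2\le\lambda^{2\gamma-1}\|q\|^2,\qquad
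\|Kq^\lambda\|_{L^2}^2=\frac1{2\pi}\int\frac{\lambda\,|\wh q(\eta)|^2}{\lambda^2+\eta^2}\,d\eta .
\]
We have $\int_1^\infty\lambda^{1-2\gamma}(\lambda^2+\eta^2)^{-1}d\lambda\sim\jb\eta^{-2\gamma}$ and $\int_1^\infty\lambda^{2\gamma-2}d\lambda<\infty$. After decreasing $\delta_0$, the last formula in \eqref{zn} thus gives
\[
\int_1^\infty\lambda^{-2\gamma}E(q^\lambda)\,d\lambda\sim\|q\|^2\qquad\text{whenever }\|q\|\le\delta_0 .
\]
By \eqref{Et}, the left side is constant as long as $\|q(t)\|\le\delta_0$. If $\delta_1$ is small, a continuity argument yields $\|q(t)\|\le Cm<\delta_0$ for all $t$. To finish, integrate \eqref{Rt} and apply \eqref{R} at times $0$ and $t$.
\end{proof}

\section{Proof of Theorem \ref{T:bound}}

We use the Carleson--Hunt theorem \cite[Chapter 6]{Gra} in the form
\begin{equation}\label{CH}
\|\Car[f]\|_{L^p}\le C_p\|\wh f\|_{L^p},\qquad f\in\Sch,\quad 1<p<\infty .
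\end{equation}
Fix $\epsilon=\frac1{10p}$ and $\gamma=\frac12-\epsilon$. Write $\M=\M^{p,d}$, $I_k=[k,k+1)$, and
\[
b_k(f)=\jb k^{\frac1{2p}}\|\wh f\|_{L^p(I_k)},\qquad \tilde b_k=b_{k-1}+b_k+b_{k+1},\qquad A=\|u_0\|_{\M}.
\]

\emph{Step 1: a pointwise inequality.}
For $\xi\in I_k$, set $N=\jb k$, $\kappa=N^{-1/2}$ and
\[
q(t,x)=\kappa^{-1}e^{-i\xi y-i\xi^3t}u(t,y),\qquad y=\kappa^{-1}x-3\xi^2t .
\]
Since $u$ is real, $u_t+u_{xxx}=6\sigma|u|^2u_x$. Hence $q$ solves \eqref{hirota} with $\alpha=-3\xi\kappa^2$ and $\beta=\kappa^3$. Both parameters are bounded uniformly in $\xi$. The norm $m(\xi)=\|q(0)\|_{H^{-\gamma}}$ is given by
\begin{equation}\label{m}
2\pi\,m(\xi)^2=(H_N*|\wh u_0|^2)(\xi),\qquad H_N(\eta)=N^{1/2}\jb{N^{1/2}\eta}^{-2\gamma}.
\end{equation}
If $m(\xi)\le\delta_1$, Proposition \ref{P:key} gives
\begin{equation}\label{pointwise}
|e^{-it\xi^3}\wh u(t,\xi)-\wh u_0(\xi)|\lesssim m(\xi)^2\big(\Car[u(t)](\xi)+\Car[u_0](\xi)\big)+(1+|t|)\,m(\xi)^3 .
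\end{equation}

\emph{Step 2: bounds for $m$.}
We claim that
\begin{equation}\label{mbounds}
\sup_\xi m(\xi)\lesssim A,\qquad \sup_k\jb k^{\frac1{2p}}\|m^2\|_{L^p(I_k)}\lesssim A^2,\qquad
\big\|\jb k^{\frac1{2p}}\|m^3\|_{L^p(I_k)}\big\|_{\ell^d}\lesssim A^3 .
\end{equation}
On $I_k$, write $m^2=m_1^2+m_2^2$, where $m_1^2$ is the contribution to \eqref{m} of the restriction of $\wh u_0$ to $[k-1,k+2)$.

For $P\in\{2p,3p,\infty\}$, put $\frac1a=1-\frac2p+\frac2P$. Then $0\le\frac1a\le1-\frac1p<2\gamma$, so $\|H_N\|_{L^a}\lesssim N^{1/p-1/P}$. Young's inequality gives
\[
\|m_1\|_{L^P(I_k)}\lesssim N^{-\frac1{2P}}\,\tilde b_k(u_0).
\]
These three estimates imply \eqref{mbounds} for $m_1$.

For $m_2$, we use $\|\wh u_0\|_{L^2(I_j)}\le\|\wh u_0\|_{L^p(I_j)}$ and $\frac1p=10\epsilon$ to get
\[
m_2^2\lesssim N^\epsilon\sum_j\jb{k-j}^{-1+2\epsilon}\jb j^{-10\epsilon}\,b_j(u_0)^2 .
\]
We bound this sum in two ways. First, $b_j(u_0)\le A$ and $\sum_j\jb{k-j}^{-1+2\epsilon}\jb j^{-10\epsilon}\lesssim N^{-8\epsilon}$, so
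\[
m_2^2\lesssim N^{-7\epsilon}A^2 .
\]
Second, $\jb j^{-10\epsilon}\le\jb j^{-3\epsilon}\lesssim N^{3\epsilon}\jb{k-j}^{-3\epsilon}$, so
\[
m_2\lesssim N^{2\epsilon}c_k,\qquad c_k^2:=\sum_j\jb{k-j}^{-1-\epsilon}b_j(u_0)^2 .
\]
Since $d\ge2$, Young's inequality gives $\|c\|_{\ell^d}\lesssim A$. As $\frac1{2p}=5\epsilon$, we conclude that $N^{\frac1{2p}}m_2^2\lesssim A^2$ and $N^{\frac1{2p}}m_2^3\lesssim A^2c_k$. This proves \eqref{mbounds}.

\emph{Step 3: the Carleson terms.}
Let $f\in\Sch$ and fix $k$. Write $f=f_1+f_2$, where $\wh f_1$ is $\wh f$ times a smooth cutoff with values in $[0,1]$, equal to $1$ on $[k-\frac12,k+\frac32]$ and supported in $[k-1,k+2]$. For $\xi\in I_k$,
\[
\Big|\int_y^\infty e^{-ix\xi}f_2\,dx\Big|
=\frac1{2\pi}\Big|\int\frac{e^{iy(\eta-\xi)}}{\eta-\xi}\wh f_2(\eta)\,d\eta\Big|
\lesssim\sum_j\jb{k-j}^{-1}\jb j^{-\frac1{2p}}b_j(f)=:e_k .
\]
We have $\jb j^{-1/(2p)}\in\ell^{4p}$ and $\jb j^{-1}\in\ell^{(4p)'}$. The inequalities of H\"older and Young therefore give $\|e\|_{\ell^d}\lesssim\|f\|_\M$. Now apply \eqref{CH} to $f_1$ and use the first two bounds in \eqref{mbounds}:
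\begin{equation}\label{carterm}
\big\|\jb k^{\frac1{2p}}\|m^2\Car[f]\|_{L^p(I_k)}\big\|_{\ell^d}\lesssim A^2\|\tilde b_k(f)+e_k\|_{\ell^d}\lesssim A^2\|f\|_\M .
\end{equation}

If $A$ is small, \eqref{pointwise} holds for all $\xi$. By \eqref{mbounds} and \eqref{carterm},
\[
\|u(t)\|_\M\le A+CA^2\|u(t)\|_\M+C(1+|t|)A^3 .
\]
The left side is finite because $u(t)\in\Sch$. Absorbing the middle term gives
\begin{equation}\label{small}
\|u(t)\|_\M\lesssim(1+|t|)A\qquad\text{for all sufficiently small }A .
\end{equation}

\emph{Step 4: large data.}
For an integer $L\ge1$, let $f_L=L^{-1}f(\cdot/L)$. Then
\[
b_k(f_L)^p=\sum_{Lk\le j<L(k+1)}\frac{\jb k^{1/2}}{L\jb j^{1/2}}\,b_j(f)^p .
\]
Each coefficient is $\gtrsim L^{-3/2}$, and their sum is $\lesssim L^{-1/2}$. Since $p\le d$, it follows that
\[
L^{-\frac3{2p}}\|f\|_\M\lesssim\|f_L\|_\M\lesssim L^{-\frac1{2p}}\|f\|_\M .
\]
Choose $L\sim(1+A)^{2p}$ so large that \eqref{small} applies to the solution $L^{-1}u(t/L^3,x/L)$. Undoing the scaling gives $\|u(t)\|_\M\lesssim L^{1/p}(1+L^3|t|)A$, which implies \eqref{bound}. \qed

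\section{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{T:gwp}(a)]
Put $s_0=\frac1{2p}$. By \cite[Theorem 2]{GV}, for $s\ge s_0$, $b>1-\frac1p$ and $b'<0$,
\begin{equation}\label{tri}
\|\partial_x(u_1u_2u_3)\|_{X^{s,b'}_p}\lesssim\prod_{j=1}^3\|u_j\|_{X^{s,b}_p}.
\end{equation}
Fix $1-\frac1p<b<1+b'<1$. The Duhamel operator, cut off to a time interval $I$ with $|I|\le1$, maps $X^{s,b'}_p$ to $X^{s,b}_p$ with norm $O(|I|^{1+b'-b})$ \cite[Section 2]{G04}. This gives the local theory \cite[Theorem 1]{GV}: existence, uniqueness and Lipschitz dependence in $X^{s,b}_p(I)\subset C(I;\FL^{s,p})$, with $|I|$ and the constants depending only on a bound for the data.

Since $\jb{\xi_1+\xi_2+\xi_3}^{s-s_0}\lesssim\sum_j\jb{\xi_j}^{s-s_0}$, the case $s_0$ of \eqref{tri} implies
\[
\|\partial_x(u^3)\|_{X^{s,b'}_p}\lesssim\|u\|_{X^{s_0,b}_p}^2\|u\|_{X^{s,b}_p}.
\]
Applied to the Picard iterates, this shows that the $\FL^{s,p}$ norm grows by at most a fixed factor on an interval whose length depends only on the $\FL^{s_0,p}$ norm. Theorem \ref{T:bound} with $d=p$ controls the latter norm. Hence Schwartz solutions with $\|u_0\|_{s,p}\le A$ satisfy
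\[
\sup_{|t|\le T}\|u(t)\|_{s,p}\le C(A,T).
\]

We can now cover $[-T,T]$ by overlapping intervals of local existence, whose number depends only on $A$ and $T$. Using a partition of unity in time, we see that $u_0\mapsto u\in X^{s,b}_p([-T,T])$ is Lipschitz on the real Schwartz functions of norm at most $A$. It extends by density. The limits solve \eqref{mkdv} by \eqref{tri}, and uniqueness follows from local uniqueness.
\end{proof}

For part (b) we need a bound on the Duhamel term. Its kernel estimate is of the frequency-restricted type used in \cite{CC}.

\begin{lemma}\label{L:infty}
Let $s>0$, and let $P<\infty$ be so large that $s':=s-\frac2P$ satisfies $\min(s',\frac12)>\frac8P$. Let $b>1-\frac1P$. Then, for $u_j\in\Sch(\R^2)$,
\[
\sup_{|t|\le T}\Big\|\int_0^te^{t'\partial_x^3}\partial_x(u_1u_2u_3)(t')\,dt'\Big\|_{s,\infty}\lesssim_T\prod_{j=1}^3\|u_j\|_{X^{s',b}_P}.
\]
\end{lemma}

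\begin{proof}
Write $\wh u_j(t,\xi)=e^{it\xi^3}\jb\xi^{-s'}\int e^{it\lambda}f_j(\lambda,\xi)\,d\lambda$. By H\"older's inequality,
\[
\int\|f_j(\lambda,\cdot)\|_{L^P}\,d\lambda\lesssim\|u_j\|_{X^{s',b}_P}.
\]
Put $\xi_3=\xi-\xi_1-\xi_2$ and $\Phi=\xi_1^3+\xi_2^3+\xi_3^3-\xi^3$. After integrating in time, it suffices to prove, uniformly in $\xi$ and $\lambda$, that
\begin{equation}\label{kernel}
\jb\xi^{1+s}\iint\prod_{j=1}^3\frac{|g_j(\xi_j)|}{\jb{\xi_j}^{s'}}\,\frac{d\xi_1d\xi_2}{\jb{\Phi+\lambda}}\lesssim1
\qquad\text{if }\|g_j\|_{L^P}=1 .
\end{equation}
By symmetry, restrict to $|\xi_1|\ge|\xi_2|\ge|\xi_3|$. For dyadic $1\le L\le M$, let $\Omega$ be the part of this region where $\jb{\xi_1}\in[M,2M)$ and $\jb{\xi_2}\in[L,2L)$. Let $d\omega=M\jb{\Phi+\lambda}^{-1}d\xi_1d\xi_2$. We claim that
\begin{equation}\label{omega}
\omega(\Omega)\lesssim\frac LM\log^2(2M).
\end{equation}

This is trivial for $M\le8$, so let $M>8$, and put $\Delta=|\xi_1|-|\xi_3|$. For fixed $\xi_2$, the function $\Phi$ is a polynomial of degree at most two in $\xi_1$. On $\Omega$ it satisfies $|\Phi|\lesssim M^3$ and $\partial_{\xi_1}\Phi=3(\xi_1^2-\xi_3^2)\sim M\Delta$. So, on the part of $\Omega$ where $\Delta\sim D$, a change of variables gives
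\begin{equation}\label{slice}
\int M\jb{\Phi+\lambda}^{-1}d\xi_1\lesssim D^{-1}\log M .
\end{equation}
If $L\le M/8$, then $\Delta\sim M$. Integrating \eqref{slice} over $|\xi_2|\le2L$ gives \eqref{omega}.

Suppose that $L>M/8$. Since $|\xi_1|$ and $|\xi_3|$ are within $\Delta$ of $|\xi_2|$, we have $\xi=l\xi_2+O(\Delta)$ for some $l\in\{-1,1,3\}$. Thus the condition $\Delta\lesssim D$ confines $\xi_2$ to a set of measure $O(D)$. By \eqref{slice}, each dyadic $D$ with $M^{-1/2}\lesssim D\lesssim M$ contributes $O(\log M)$. The remaining part, where $\Delta\le M^{-1/2}$, has area $O(M^{-1})$ and contributes $O(1)$. This proves \eqref{omega}.

Next, $\int_\Omega|g_j(\xi_j)|^Pd\omega\lesssim M^2$, and $\jb\xi\lesssim M$ if $\Omega$ is not empty. Since $P>6$, H\"older's inequality bounds the contribution of $\Omega$ to \eqref{kernel} by
\[
CM^s(ML)^{-s'}M^{6/P}(L/M)^{1/2}\log^2(2M)\lesssim M^{\frac8P-\min(s',\frac12)}\log^2(2M).
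\]
This is summable over dyadic $L\le M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gwp}(b)]
Take $P$ and $s'$ as in Lemma \ref{L:infty}. Then $\FL^{s,\infty}\subset\FL^{s',P}$ and $s'>\frac1{2P}$. Part (a) gives a global solution in $X^{s',b}_P([-T,T])$, with Lipschitz dependence on bounded sets of data. By density, the expression in Lemma \ref{L:infty} is a bounded trilinear map from $(X^{s',b}_P)^3$ to $C([-T,T];\FL^{s,\infty})$. Both assertions now follow from
\[
e^{t\partial_x^3}u(t)=u_0+2\sigma\int_0^te^{t'\partial_x^3}\partial_x(u^3)\,dt' .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:more}]
(a) The contraction argument of \cite[Theorem 1.1]{CGH} gives a local existence time and a Lipschitz constant depending only on the $\M^{p,d}$ norm. For $d<\infty$, Schwartz functions are dense. So \eqref{bound} gives global well-posedness, exactly as in the last paragraph of the proof of Theorem \ref{T:gwp}(a).

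For $d=\infty$, we have $\M^{p,\infty}\subset H^{-\gamma}$ with $\gamma=\frac12-\frac1{10p}$. Truncating and smoothing $\wh u_0$, we find real Schwartz data $u_{0,j}\to u_0$ in $H^{-\gamma}$ with $\limsup\|u_{0,j}\|_{\M^{p,\infty}}\le\|u_0\|_{\M^{p,\infty}}$. By \cite{HKV}, the solutions converge in $H^{-\gamma}$ at each time. Fatou's lemma then gives \eqref{bound} for the limit.

(b) Apply Proposition \ref{P:key}, with the same $\gamma$ and $(\alpha,\beta)=(1,0)$, to $q=e^{-i\xi x-i\xi^2t}\Psi(t,x+2\xi t)$. This gives \eqref{pointwise} for $\Psi$, with $e^{it\xi^2}$ in place of $e^{-it\xi^3}$ and with $2\pi m^2=H_1*|\wh\Psi(0)|^2$. By Young's inequality, $\|m\|_{L^\infty}+\|m\|_{L^{3p}}\lesssim\|\Psi(0)\|_{0,p}$. For small Schwartz data, \eqref{CH} therefore yields
\[
\|\Psi(t)\|_{0,p}\lesssim(1+|t|)\|\Psi(0)\|_{0,p}.
\]
The scaling $\Psi\mapsto L^{-1}\Psi(t/L^2,x/L)$ multiplies the norm by $L^{-1/p}$, so we get an a priori bound for all Schwartz data. Equation \eqref{nls} is locally well-posed in $\FL^{0,p}$ by contraction, with time depending only on the norm \cite{G05}. We conclude as before.
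\end{proof}

\section{Norm inflation}

We shall use that $\|\cdot\|_{s,p}$ is lower semicontinuous under convergence in $\Sch'$ for $1<p\le\infty$. This follows by duality.

\subsection{Two constructions for the Schr\"odinger equation}

\begin{proposition}\label{P:nls}
Let $Q>1$.

\textup{(a)} For $2<p\le\infty$, there are $T>0$ and a Schwartz solution of \eqref{nls} with $\|\wh\Psi(T)\|_{L^p}>Q\|\wh\Psi(0)\|_{L^p}$.

\textup{(b)} There are $T>0$ and a Schwartz solution of \eqref{nls} with $\|\wh\Psi(0)\|_{L^\infty}<Q^{-1}$ and $\|\wh\Psi(T)\|_{L^\infty}>Q$.
\end{proposition}

\begin{proof}
For $0<h\le1$, let $v(\tau,y)$ solve
\begin{equation}\label{semi}
iv_\tau+hv_{yy}=2\sigma|v|^2v,\qquad \tau_0\le\tau\le\tau_1 .
\end{equation}
Then $\Psi(t,x)=h^{1/2}v(\tau_0+ht,hx)$ solves \eqref{nls}, and
\begin{equation}\label{resc}
\wh\Psi(t,\eta)=h^{-1/2}\,\wh v(\tau_0+ht,\eta/h).
\end{equation}
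We take $T=(\tau_1-\tau_0)/h$. All other parameters are fixed before $h\to0$, and the constants in $O(\cdot)$ may depend on them.

Put $\|f\|_h=\|f\|_{L^2}+\|hf_y\|_{L^2}$, so that $\|f\|_{L^\infty}\le h^{-1/2}\|f\|_h$. Suppose that a Schwartz-valued function $V$ satisfies $\|V\|_{L^\infty}+\|hV_y\|_{L^\infty}=O(1)$ and solves \eqref{semi} up to an error that is $O(h)$ in $\|\cdot\|_h$. Then the solution with $v(\tau_0)=V(\tau_0)$ satisfies
\begin{equation}\label{close}
\sup_{\tau_0\le\tau\le\tau_1}\|v-V\|_h=O(h).
\end{equation}
Indeed, the linear flow preserves $\|\cdot\|_h$, and $\||v|^2v-|V|^2V\|_h=O(\|v-V\|_h)$ as long as $\|v-V\|_{L^\infty}\le1$. Gronwall's inequality gives \eqref{close} on that time interval. Hence $\|v-V\|_{L^\infty}=O(h^{1/2})$, which closes the bootstrap for small $h$.

(a) Take $\tau_0=0$, $g(y)=e^{-y^2}$ and $V=g\,e^{2i\sigma(\tau_1-\tau)g^2}$. The error is $hV_{yy}$, so \eqref{close} applies. Thus $\liminf_{h\to0}\|\wh v(\tau_1)\|_{L^p}\ge\|\wh g\|_{L^p}$.

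Given $\epsilon>0$, remove from $\R$ a set on which $\int g<\epsilon$, leaving three bounded intervals on which $|(g^2)''|$ is bounded below. Van der Corput's lemma gives $\|\wh V(0)\|_{L^\infty}\le\epsilon+C_\epsilon\tau_1^{-1/2}$. Since $\|V(0)\|_{L^2}=\|g\|_{L^2}$, it follows that $\|\wh V(0)\|_{L^p}\to0$ as $\tau_1\to\infty$, for every $p>2$. Choose $\tau_1$ large and then $h$ small. The rescaling \eqref{resc} does not change the ratio of the two norms.

(b) Fix a nonzero $a_0\in C_c^\infty((1,2))$ with $0\le a_0\le1$. Fix an even real $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $0<\epsilon\le1$ and $L>2$, put $\tau_0=1$, $\tau_1=2L$, $a=\epsilon a_0$, and
\[
B_0(y)=\epsilon\,\frac{\chi(y/L)-\chi(y/2)}{y}.
\]
The function $B_0$ is odd and supported in $2\le|y|\le2L$. The Fourier transform of $\mathrm{p.v.}\,\frac1y$ is bounded, and the $L^1$ norm of the Fourier transform of $\chi(\cdot/L)$ does not depend on $L$. Together with Frullani's formula, this gives
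\begin{equation}\label{B0}
\|\wh B_0\|_{L^\infty}\le C\epsilon\quad\text{uniformly in }L,\qquad \int_0^\infty B_0=\epsilon\log\frac L2 .
\end{equation}

Let $\varphi=y^2/(4\tau)$ and define
\begin{align*}
V&=Ae^{i\varphi/h}+h^{1/2}B+h^{3/2}Fe^{2i\varphi/h},\\
A&=\tau^{-1/2}a(y/\tau)\exp\big(-2i\sigma a(y/\tau)^2\log\tau\big),\\
B&=B_0(y)\exp\Big(-4i\sigma\int_1^\tau a(y/\tau')^2\,\frac{d\tau'}{\tau'}\Big),\\
F&=-\sigma A^2\bar B/\varphi_y^2 .
\end{align*}
The three amplitudes are smooth and compactly supported, since $\varphi_y\ge\frac12$ on the support of $A$. We have $\varphi_\tau+\varphi_y^2=0$ and
\[
i(A_\tau+2\varphi_yA_y+\varphi_{yy}A)=2\sigma|A|^2A,\qquad iB_\tau=4\sigma|A|^2B,\qquad -2\varphi_y^2F=2\sigma A^2\bar B .
\]
When $V$ is inserted in \eqref{semi}, these identities cancel all terms of order $h^{-1}$, $1$ and $h^{1/2}$. The error is a finite sum of terms $h^\nu e^{il\varphi/h}G(\tau,y)$, with $\nu\ge1$, $l\in\mathbb Z$, and $G$ smooth, compactly supported and independent of $h$. So \eqref{close} applies.

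By van der Corput's lemma, the Fourier transform of $ae^{iy^2/(4h)}$ is bounded by $C\epsilon h^{1/2}$. By \eqref{resc} and \eqref{B0},
\begin{equation}\label{init}
\limsup_{h\to0}\|\wh\Psi(0)\|_{L^\infty}\le C\epsilon,\qquad\text{with $C$ independent of $\epsilon$ and $L$.}
\end{equation}

At time $\tau_1$, nonstationary phase shows that $h^{-1/2}Ae^{i\varphi/h}\to0$ in $\Sch'$. With \eqref{close}, this gives $h^{-1/2}v(\tau_1)\to B(\tau_1)$ in $\Sch'$. For $y<0$ we have $B(\tau_1)=B_0$. For $2\le y\le2L$, the substitution $\zeta=y/\tau'$ gives $B(\tau_1)=e^{-i\theta_0}B_0$, where
\[
\theta_0=4\sigma\int_1^2a(\zeta)^2\,\frac{d\zeta}\zeta,\qquad 0<|\theta_0|\le4\log2<2\pi .
\]
By lower semicontinuity and \eqref{B0},
\[
\liminf_{h\to0}\|\wh\Psi(T)\|_{L^\infty}\ge\Big|\int B(\tau_1)\,dy\Big|=\epsilon\,|e^{-i\theta_0}-1|\log\frac L2 .
\]
The number $\theta_0$ does not depend on $L$. In view of \eqref{init}, it suffices to choose $\epsilon$ small, then $L$ large, and then $h$ small.
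\end{proof}

\subsection{Transfer to the modified KdV equation}

\begin{lemma}\label{L:stab}
Let $u$ be a Schwartz solution of \eqref{mkdv}. Let $U\in C^1([0,t_1];\Sch)$ be real, with $\|U(t)\|_{W^{3,\infty}}\le M$. Put $F=U_t+U_{xxx}-2\sigma(U^3)_x$ and
\[
\mathcal E=e^{C_0M^2t_1}\Big(\|u(0)-U(0)\|_{H^2}+\int_0^{t_1}\|F\|_{H^2}\,dt\Big),
\]
where $C_0$ is a suitable absolute constant. If $\mathcal E<M$, then $\|u-U\|_{H^2}\le\mathcal E$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
The difference $v=u-U$ solves $v_t+v_{xxx}=2\sigma(3U^2v+3Uv^2+v^3)_x-F$. For $j\le2$, apply $\partial_x^j$ and pair with $\partial_x^jv$. Integrate by parts in the top order term $6\sigma(U+v)^2\partial_x^{j+1}v$. In the other nonlinear terms, put the most differentiated factor $v$ in $L^2$ and use $H^2\subset W^{1,\infty}$. This gives
\[
\frac d{dt}\|v\|_{H^2}\le C(M+\|v\|_{H^2})^2\|v\|_{H^2}+\|F\|_{H^2}.
\]
The claim follows from Gronwall's inequality and a continuity argument.
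\end{proof}

\begin{lemma}\label{L:transfer}
Let $\Psi$ be a Schwartz solution of \eqref{nls}, and let $T>0$, $s\in\R$ and $2\le p\le\infty$. Let $N=N(\ve)\ge1$ satisfy $N\ve\to0$ as $\ve\to0$. Put
\[
t_\ve=\frac T{3N^3\ve^2},\qquad \Lambda=\jb N^s(N\ve)^{1/p}.
\]
Then the solutions $u^\ve$ of \eqref{mkdv} with data $2N\ve\Re\big(e^{-iNx}\Psi(0,N\ve x)\big)$ satisfy
\[
\limsup_{\ve\to0}\Lambda^{-1}\|u^\ve(0)\|_{s,p}\le2\|\wh\Psi(0)\|_{L^p},\qquad
\liminf_{\ve\to0}\Lambda^{-1}\|u^\ve(t_\ve)\|_{s,p}\ge\|\wh\Psi(T)\|_{L^p}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\jb{-N+N\ve\eta}^s\le\jb N^s(1+N\ve|\eta|)^{|s|}$.

For the second, write $u^\ve(t,x)=Nu(N^3t,Nx)$, so that $u$ also solves \eqref{mkdv}. Put $t_1=T/(3\ve^2)$, $\mathsf e=e^{-i(x+t)}$, $g=\Psi(3\ve^2t,\ve(x+3t))$, and
\[
U=2\Re\Big(\ve\,\mathsf e\,g-\frac\sigma4\,\ve^3\mathsf e^3g^3\Big).
\]
By \eqref{nls} and the identity $(\partial_t+\partial_x^3)\mathsf e^3=24i\mathsf e^3$, both $U_t+U_{xxx}$ and $2\sigma(U^3)_x$ are equal to
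\[
2\Re\Big(-6i\sigma\ve^3\big(\mathsf e\,|g|^2g+\mathsf e^3g^3\big)\Big)
\]
up to finitely many terms $\ve^j\mathsf e^lG(3\ve^2t,\ve(x+3t))$ with $j\ge4$, $l\in\mathbb Z$ and $G\in C([0,T];\Sch)$. Thus $\|F\|_{H^2}=O(\ve^{7/2})$ on $[0,t_1]$. Also $\|u(0)-U(0)\|_{H^2}=O(\ve^{5/2})$. Lemma \ref{L:stab} with $M=C\ve$ gives
\[
\|u(t_1)-2\ve\Re(\mathsf e\,g)(t_1)\|_{L^2}=O(\ve^{3/2}).
\]
By Plancherel's theorem,
\[
|\wh{u^\ve}(t_\ve,-N+N\ve\eta)|=|\wh u(t_1,-1+\ve\eta)|\longrightarrow|\wh\Psi(T,\eta)|\qquad\text{in }L^2_{\rm loc}(d\eta).
\]
Since $\jb{-N+N\ve\eta}/\jb N\to1$ locally uniformly, the second bound follows by passing to almost everywhere convergent subsequences and using Fatou's lemma.
\end{proof}

Lemma \ref{L:stab} also shows that distant solutions decouple. Let $u_0,\dots,u_{J-1}$ be Schwartz solutions, and let $u^R$ be the solution with data $\sum_ju_j(0,\cdot-jR)$. For $U=\sum_ju_j(t,\cdot-jR)$, the error $F$ consists of cross terms, which tend to $0$ in $L^1([0,t_0];H^2)$ as $R\to\infty$. Hence, for each $t_0>0$,
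\begin{equation}\label{decouple}
\Big\|u^R(t_0)-\sum_{j=0}^{J-1}u_j(t_0,\cdot-jR)\Big\|_{H^2}\to0\qquad(R\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:ill}]
By the symmetry $u(t,x)\mapsto u(-t,-x)$, we may assume that $t_0>0$. In Lemma \ref{L:transfer}, choose $N=(T/(3t_0\ve^2))^{1/3}$. Then
\[
t_\ve=t_0,\qquad N\to\infty,\qquad N\ve\sim N^{-1/2},\qquad \Lambda\sim N^{s-\frac1{2p}} .
\]

\emph{The case $f=0$, $(s,p)=(0,\infty)$.}
Here $\Lambda=1$, so Proposition \ref{P:nls}(b) gives the result. Also $\|u^\ve(0)\|_{L^2}=O((N\ve)^{1/2})\to0$.

\emph{The case $f=0$, $s<\frac1{2p}$.}
Here $\Lambda\to0$. Proposition \ref{P:nls}(a) gives a Schwartz solution $u$ with
\begin{equation}\label{ratio}
0<\|u(0)\|_{s,p}<\delta/2,\qquad \|u(t_0)\|_{s,p}>4\delta^{-2}\|u(0)\|_{s,p}.
\end{equation}
We enlarge both norms by the same factor, using distant copies of $u$.

Let $D_J(y)=\sum_{j=0}^{J-1}e^{-ijy}$, and let $\nu_J$ be its $L^p$ norm for the normalized measure on $\R/2\pi\mathbb Z$. Then $\nu_1=1$, $\nu_J\ge\sqrt J$ and $\nu_{J+1}\le\nu_J+1\le2\nu_J$. So we can fix $J$ with
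\begin{equation}\label{J}
\delta/4\le\nu_J\|u(0)\|_{s,p}<\delta/2 .
\end{equation}
For $g\in\Sch$, averaging over the periods of $D_J(R\,\cdot)$ gives
\begin{equation}\label{average}
\|\jb\xi^s\wh g(\xi)D_J(R\xi)\|_{L^p}\to\nu_J\|g\|_{s,p}\qquad(R\to\infty).
\end{equation}
For $p=\infty$ this follows instead from the uniform continuity of $\jb\xi^s\wh g$. Let $u^R$ be the solution with data $\sum_{j=0}^{J-1}u(0,\cdot-jR)$. By \eqref{J} and \eqref{average}, $\|u^R(0)\|_{s,p}<\delta$ for large $R$.

Put $F_R=\jb\xi^s|\wh{u^R}(t_0,\xi)|$ and $G_R=\jb\xi^s|\wh u(t_0,\xi)D_J(R\xi)|$. By \eqref{decouple}, $F_R-G_R\to0$ locally in measure. We claim that
\begin{equation}\label{final}
\liminf_{R\to\infty}\|F_R\|_{L^p}\ge\nu_J\|u(t_0)\|_{s,p}.
\end{equation}
If $p<\infty$, then $G_R-\min(F_R,G_R)\to0$ in $L^p$ by dominated convergence, and \eqref{average} gives \eqref{final}. If $p=\infty$ and $0<c<J\|u(t_0)\|_{s,\infty}$, the sets $\{G_R>c\}$ lie in a fixed compact set, and their measure is bounded below for large $R$. This again gives \eqref{final}. By \eqref{ratio} and \eqref{J}, the right side of \eqref{final} exceeds $\delta^{-1}$.

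\emph{General $f$.}
Let $v$ be a solution with the required properties for $f=0$. Let $u^R$ be the solution with data $f+v(0,\cdot-R)$. By \eqref{decouple}, $u^R(t_0,\cdot+R)\to v(t_0)$ in $\Sch'$. By translation invariance and lower semicontinuity, $u^R$ has the required properties for large $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:generic}]
Real Schwartz functions are dense in $Y$, and $Y$ embeds in $H^\nu$ for some $\nu>-\frac12$. By \cite{HKV}, the function $u_0\mapsto\|u(t)\|_{s,p}\in[0,\infty]$ is therefore lower semicontinuous on $Y$. So the sets
\[
\{u_0\in Y:\ \|u(t)\|_{s,p}>k\},\qquad t\in\mathbb Q\setminus\{0\},\quad k\in\mathbb N,
\]
are open. They are dense by Theorem \ref{T:ill}. Baire's theorem completes the proof.
\end{proof}

\begin{remark}
For $d=p>2$, some growth in $t$ is necessary in \eqref{bound}. To see this, take $N=1$ in Lemma \ref{L:transfer}, so that $\Lambda\to0$ for every $s$, and argue as in \eqref{ratio}--\eqref{final} with $t_0=t_\ve$. This gives arbitrarily small data in $\FL^{s,p}$ whose solutions become arbitrarily large at late times. We do not claim that the linear rate in \eqref{bound} is optimal.
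\end{remark}

\end{document}
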